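# On the lifetime of localized vibrations in a gapless random chain: beyond all orders of the golden rule

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an unpinned atomic chain with random springs or random masses, all but a vanishing fraction of the normal modes are proved to live longer than any inverse power of the anharmonicity. This holds at any disorder strength and in the thermodynamic limit. It covers classical and quantum thermal equilibrium, as well as one quantum added to the interacting ground state. The three-mode golden rule therefore does not give the lifetime of a typical mode at weak anharmonicity.

---

Disorder confines many vibrations of a solid to small regions. These "locons" coexist with long sound waves, or "propagons", which disorder scatters only weakly. In a random chain the two are joined continuously, since the localization length grows as $\omega^{-2}$ at low frequency [1]. An anharmonic coupling $\lambda$ lets the modes exchange energy. How long does a locon keep the energy it has?

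Two answers have been proposed. (i) The golden rule gives a lifetime of order $\lambda^{-2}$. The fracton theory [2] attributed the decay to propagon-assisted hopping. Fabian [3], following Ref. [4], argued from scaling and from a computation on a random-spring chain that three-locon processes dominate at high frequency. Their overlaps are rare but strong, and the resulting rate follows the joint density of states. A $\lambda^{-2}$ law has also been proposed for random-mass chains in the thermodynamic limit [5]; see Ref. [6] for a recent review. (ii) A locon sees a discrete local spectrum, so an averaged rate need not describe any actual decay [7], and relaxation may be nonperturbative [8]. For electrons coupled to the phonons of a random chain, Banerjee and Altman [9] argued that low-order processes are ineffective despite the diverging localization length.

The strongest proof known to me in support of (ii) is due to De Roeck, Huveneers and Prośniak [10]. They show that most mode energies of a classical disordered Klein–Gordon chain stay correlated for longer than any power of $1/\lambda$. That chain is pinned to a substrate, so it has a frequency gap, a bounded localization length and no propagons. For unpinned chains, the bounds I know that are uniform in the length concern the ordered classical case and stop at times of order $\lambda^{-2}$ [11].

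Here I prove (ii) for the gapless chain, both classically and quantum mechanically. The zero-temperature decay problem of Ref. [3] is included. The main new step is a nonresonance estimate that allows arbitrarily soft modes to take part in a process.

Take atoms $a=0,\dots,N$ with masses $M_a$ and displacements $u_a$, joined by springs $K_1,\dots,K_N$. The ends are free, the center of mass is at rest, and $\hbar=k_B=1$. With $y_a=\sqrt{K_a}(u_a-u_{a-1})$, the energy is

$$
H=\sum_{a=0}^N\frac{p_a^2}{2M_a}+\sum_{a=1}^N U_a(y_a),\qquad U_a(y)=\frac{y^2}{2}+\lambda g_ay^3+\lambda^2h_ay^4. \tag{1}
$$

The coefficients obey $g_a^2\le h_a\le\bar h$, so that $U_a''\ge1/4$. They are otherwise arbitrary and may depend on the disorder. I write $H=V_0+\lambda V_1+\lambda^2V_2$.

Let $m_a$ be independent variables with a common bounded density $\rho$ supported in $[m_-,m_+]\subset(0,\infty)$. I treat random springs ($K_a=1/m_a$, $M_a=1$) and random masses ($K_a=1$, $M_a=m_a$). The first case contains the spring distribution of Ref. [3] for every $0<b<1$. The disorder average is $\mathbb E$. Constants $c,C>0$ may depend on $\rho$, $\bar h$ and the fixed orders, degrees and temperature, but never on $N$, $\lambda$ or the length scales introduced below.

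Collect the variables into $z_{2a}=p_a/\sqrt{M_a}$ and $z_{2a-1}=y_a$. Let $\{\,,\}$ be the Poisson bracket, or $-\mathrm i[\,,]$ in the quantum case. Then $V_0=\frac12\sum z_\alpha^2$ and $\{z_\alpha,z_\beta\}=A_{\alpha\beta}$, where $A$ is antisymmetric and tridiagonal:

$$
A_{\alpha,\alpha+1}=\sqrt{w_\alpha w_{\alpha+1}},\qquad w_{2a}=1/M_a,\quad w_{2a-1}=K_a .
$$

Its orthonormal eigenvectors satisfy $A\psi_j=-\mathrm i\omega_j\psi_j$ for $j=-N,\dots,N$. Here $\omega_{-j}=-\omega_j$, $\psi_{-j}=\bar\psi_j$, and $0<\omega_j\le\omega_{\max}=2/\sqrt{m_-}$ for $j>0$. The occupation number, or classical action, of mode $i>0$ is

$$
I_i=b_i^\dagger b_i,\qquad b_i=\omega_i^{-1/2}\sum_\alpha\bar\psi_i(\alpha)z_\alpha .
$$

Polynomials in $z$ are written with symmetric coefficient tensors (Weyl ordering). The norm $\|f\|_1$ is the sum of the absolute values of the coefficients.

**Theorem.** *Fix an integer $n\ge1$, a number $\epsilon\in(0,1)$ and a temperature $T>0$. There are $\kappa,\lambda_0>0$ with the following property. For $0<\lambda<\lambda_0$ and all $N\ge1/\lambda$ there is an exceptional set of modes, of expected size at most $\lambda^\kappa N$, such that every other mode $i$ satisfies (a)–(c).*

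*(a) There is a polynomial $\tilde I_i$ of degree at most $n+2$ with*

$$
\|\tilde I_i-I_i\|_1\le\lambda^{1-\epsilon},\qquad \|\{\tilde I_i,H\}\|_1\le\lambda^{n+1-\epsilon}.
$$

*(b) In the classical or quantum Gibbs state of $H$ at temperature $T$,*

$$
\big\langle (I_i(t)-I_i(0))^2\big\rangle\le\lambda^{2-\epsilon}\qquad\text{for }|t|\le\lambda^{-n}.
$$

*(c) Let $\Omega$ be the quantum ground state of $H$, and start from $b_i^\dagger\Omega/\|b_i^\dagger\Omega\|$. At every time $|t|\le\lambda^{-n}$, mode $i$ contains exactly one quantum with probability at least $1-\lambda^{2-\epsilon}$.*

Classically, the kinetic energy alone gives $I_i$ a variance $T^2/2\omega_i^2$. Thus (b) says that its normalized autocorrelation stays within $C\lambda^{2-\epsilon}$ of one. Rescaling $z$ turns this into a statement about fixed anharmonicity at the low temperature $\lambda^2T$.

The proof starts with three properties of the harmonic chain. The eigenvalue equation for $\sigma_\alpha=\sqrt{w_\alpha}\,\psi(\alpha)$ reads $\sigma_{\alpha+1}-\sigma_{\alpha-1}=-\mathrm i\omega\sigma_\alpha/w_\alpha$. Eliminating the sublattice on which $w=1$ gives, in both models,

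$$
2s(a)-s(a+1)-s(a-1)=Em_as(a),\qquad E=\omega^2. \tag{2}
$$

The boundary conditions are Dirichlet for random springs and Neumann for random masses. Normalize $\sum_a m_as_j(a)^2=1$. Then $|\psi_j|^2=m_as_j(a)^2/2$ on the random sublattice. On the other sublattice, $|\psi_j|$ is at most $C/|\omega_j|$ times the sum of the two adjacent values of $|s_j|$. The eigenvalues are simple, and

$$
\partial E_j/\partial m_a=-E_js_j(a)^2. \tag{3}
$$

Comparison with the ordered chain by the min–max principle gives $\omega_j\ge cj/N$ for $j>0$.

First I need a localization length bounded by some power of $1/\omega$. Such bounds are known [1,12]. I include a short proof, using ideas of Kunz and Souillard and of Furstenberg [13], because $\rho$ need not be smooth.

**Lemma 1.** *For $0<\omega\le1$,*

$$
\mathbb E\sum_{|\omega_j|\ge\omega}|\psi_j(\alpha)\psi_j(\beta)|\le C\omega^{-10}e^{-c\omega^4|\alpha-\beta|}.
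$$

*Proof.* It suffices to bound $\mathbb E\sum_{\omega_j\ge\omega}|s_j(a)s_j(a')|$ by $C\omega^{-8}e^{-c\omega^4(a'-a)}$ for $a'\ge a+2$. For closer sites, completeness bounds the sum by a constant.

Let $s^+$ and $s^-$ solve Eq. (2) with the right and left boundary condition, respectively. The ratios $\zeta^\pm=s^\pm(a\pm1)/s^\pm(a)$ do not depend on $m_a$. With finitely many exceptions, $E$ is an eigenvalue exactly when $Em_a=2-\zeta^+-\zeta^-$. Changing variables from $m_a$ to $E$ by Eq. (3) turns the expectation into

$$
\int_{\omega^2\le E\le\omega_{\max}^2}\frac{dE}{E}\;\mathbb E\left[\rho\Big(\frac{2-\zeta^+-\zeta^-}{E}\Big)\left|\frac{s^+(a')}{s^+(a)}\right|\right]. \tag{4}
$$

By Eq. (2), the ratios $s^-(a)/s^-(a-1)$ and $s^+(a'-1)/s^+(a')$ have densities at most $C/E$. Whenever $1/\zeta$ has such a density,

$$
\mathbb E\,\rho\Big(\frac{2-t-\zeta}{E}\Big)\le\frac{C}{E(1+t^2)}. \tag{5}
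$$

Indeed, only $|\zeta+t|\le C$ contributes, and for large $|t|$ this confines $1/\zeta$ to an interval of length $C/t^2$. The bound also holds for the values $\zeta^-=0,1$ that occur at the first site.

Put $v_a=(s^+(a),s^+(a+1))$. Then $v_{a-1}=T_av_a$, with

$$
T_a=\begin{pmatrix}2-Em_a&-1\\1&0\end{pmatrix}.
$$

Averaging over $\zeta^-$ with Eq. (5) bounds the expectation in Eq. (4) by $CE^{-1}\mathbb E(|v_{a'-2}|/|v_a|)$. A second use of Eq. (5) shows that the slope $s^+(a'-2)/s^+(a'-1)$ has density at most $CE^{-2}/(1+t^2)$. So the direction of $v_{a'-2}$ has density at most $CE^{-2}$, and it is independent of $T_{a+1},\dots,T_{a'-2}$.

Regard $f\in L^2(S^1)$ as a function on the plane, homogeneous of degree $-1$. For $\det T=1$ the map $\pi(T)f=f\circ T$ is unitary. With $\mathcal P=\mathbb E\,\pi(T_a)$, the preceding bound on the direction gives

$$
\mathbb E(|v_{a'-2}|/|v_a|)\le CE^{-2}\langle1,\mathcal P^{a'-a-2}1\rangle .
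$$

It remains to prove $\|\mathcal P^2\|\le1-cE^2$.

Let $\|f\|=1$, and suppose that the cone $Y=\{|v_1|<|v_2|\}$ carries at least half of $\|f\|^2$. Let $\mathsf u_t$ be the shear $(v_1,v_2)\mapsto(v_1+tv_2,v_2)$. For $|t|\ge2$ the cones $Y$, $\mathsf u_tY$ and $\mathsf u_{-t}Y$ are disjoint, so $f$ has norm at most $1/2$ on one of the last two. Hence $\|\pi(\mathsf u_t)f-f\|\ge2^{-1/2}-1/2$. For bounded $t\ne0$, iterating the shear $\lceil2/|t|\rceil$ times gives $\|\pi(\mathsf u_t)f-f\|\ge c|t|$. If $Y$ carries less than half, the same holds for the transposed shears.

For independent copies $T,T'$ we have $1-\|\mathcal Pf\|^2=\frac12\mathbb E\|\pi(TT'^{-1})f-f\|^2$. The same identity holds for $\mathcal P^*$ with $T^{-1}T'$. These two matrices are shears of the two kinds, with parameter $\pm E(m-m')$. Therefore

$$
\min(\|\mathcal Pf\|,\|\mathcal P^*f\|)\le(1-cE^2)\|f\|.
$$

Apply this to $f=\mathcal Pf_0$, and in the second alternative use $\|f\|^2=\langle \mathcal P^*f,f_0\rangle$. Either way, $\|\mathcal P^2f_0\|\le(1-cE^2)\|f_0\|$. ∎

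Next I exclude near resonances in a finite segment. Its frequencies are correlated, because they depend on the same $m_a$. As in Klopp's work on pairs of eigenvalues [14], the task is to show that their gradients cannot cancel.

**Lemma 2.** *For each $d\ge2$ there is an integer $\nu$ such that, for Eq. (2) on $L$ sites with Dirichlet ends, the following holds with probability at least $1-C/L$. For all integers $k_j$ with $0<\sum|k_j|\le d$,*

$$
\Big|\sum_j k_j\omega_j\Big|\ge L^{-\nu}.
$$

*Proof.* We may take $L$ large. All $E_j$ are at least $cL^{-2}$.

*Step 1: level spacing.* Minami's estimate [15] concerns an Anderson Hamiltonian on $L$ sites whose independent potentials have density at most $\rho_0$. It says that an interval of length $\eta$ contains two or more eigenvalues with probability at most $C(\rho_0L\eta)^2$.

Put $\eta=L^{-7}$. If two $E_j$ differ by less than $\eta$, both lie within $2\eta$ of a point $E\ge cL^{-2}$ of a grid of mesh $\eta$. By min–max, the Anderson Hamiltonian with potential $-Em_a$ then has two eigenvalues in $[-C\eta,C\eta]$. Here $\rho_0\le CL^2$. Summing over the grid, all gaps are at least $\eta$ except with probability $C\eta^{-1}(L^3\eta)^2=C/L$.

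*Step 2: gradient.* Let $\Delta=\sum k_j\omega_j$, and label the modes present by $1,\dots,q$, with $q\le d$. By Eq. (3), $\partial\Delta/\partial m_a=-Q(a)/2$, where

$$
Q(a)=\sum_{j=1}^q c_js_j(a)^2,\qquad c_j=k_j\omega_j .
$$

Put $\tau=L^{-2-9d(4d+1)}$. I claim that, with probability at most $C/L$, the gaps are at least $\eta$ while some $\Delta$ has $|Q(a)|\le\tau$ for all $a$.

On that event choose $a_0$ with $s_1(a_0)^2\ge c/L$. Consider a window starting at $a_0$ and made of $2d(4d+1)$ blocks of $d+1$ sites. It fits on at least one side of $a_0$, and by reflection we may take the right side. The data

$$
\xi=\big(c_j,E_j,s_j(a_0-1),s_j(a_0)\big)_{j\le q}
$$

lie in a bounded subset of $\mathbb R^{4q}$. Together with the $m_a$ in the window, they determine $Q$ there through the recursion (2), with a bounded Lipschitz constant. Round $\xi$ to a grid of mesh $\tau$. The rounded data give $|Q|\le C\tau$ throughout the window and still satisfy

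$$
|c_1|\ge c/L,\qquad s_1(a_0)^2\ge c/L,\qquad |E_1^2-E_j^2|\ge cL^{-9}\quad(j\ne1).
$$

There are at most $CL\tau^{-4d}$ choices of $a_0$ and grid point. Fix one. The data are now deterministic, and the $m_a$ are independent.

The transfer matrices have bounded inverses. So in each block $s_1(a)^2\ge c/L$ holds at the first site or, failing that, at the second. Call this site $a$, and condition on all $m$ to its left. Then $Q(a+p)$ is a polynomial of degree at most two in each of $m_a,\dots,m_{a+p-1}$. The coefficient of the product of their squares is

$$
\mu_p=\sum_j c_jE_j^{2p}s_j(a)^2 .
$$

The number $c_1s_1(a)^2\prod_{j\ne1}(E_1^2-E_j^2)$ is a linear combination of $\mu_0,\dots,\mu_{q-1}$ with bounded coefficients. Hence $|\mu_p|\ge cL^{-9d}$ for some $p<d$.

If $p=0$, then $|Q(a)|\le C\tau$ is impossible. Otherwise, note that a quadratic in one $m$ is smaller in modulus than $t$ times its leading coefficient with probability at most $C\sqrt t$. Applying this to the $p$ variables in turn bounds the conditional probability of $|Q(a+p)|\le C\tau$ by $C(L^{9d}\tau)^{1/(2d)}$. Multiplying over the blocks and summing over the choices gives

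$$
CL\tau^{-4d}(L^{9d}\tau)^{4d+1}=C/L,
$$

as claimed.

*Step 3: small values.* Order the eigenvalues increasingly. Fix the $k_j$, a site $a$, and all $m$ except $m_a$. Cut $[m_-,m_+]$ into $O(L^8/\tau)$ intervals of length at most $c\tau L^{-8}$.

Suppose an interval contains a point where the gaps are at least $\eta$ and $|\partial\Delta/\partial m_a|\ge\tau/2$. Throughout that interval the gaps exceed $\eta/2$, and second-order perturbation theory gives $|\partial^2\Delta/\partial m_a^2|\le CL^8$. The first derivative therefore stays above $\tau/4$ in modulus, and $|\Delta|<\delta$ holds on a subset of length at most $8\delta/\tau$. Summing over the intervals, the sites and the at most $(2L+1)^d$ choices of $k_j$ gives probability $CL^{d+9}\delta/\tau^2$. Take $\delta=L^{-\nu}=\tau^2L^{-d-10}$. ∎

I now return to the whole chain. Fix an index $x$ and let $B(r)=\{\alpha:|\alpha-x|\le r\}$. Let $\mathcal L(\ell)$ be the event

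$$
\sum_{\alpha\in B(\ell)}\ \sum_{\beta\notin B(\ell^6)}\ \sum_{|\omega_j|\ge1/\ell}|\psi_j(\alpha)\psi_j(\beta)|\le e^{-2\ell}.
$$

By Lemma 1 and Markov's inequality, it fails with probability at most $C/\ell$. Call a mode *$\ell$-near* if $|\omega_j|\ge1/\ell$ and $\max_{B(\ell)}|\psi_j|\ge e^{-\ell}$. On $\mathcal L(\ell)$, every such mode obeys

$$
\sum_{\beta\notin B(\ell^6)}|\psi_j(\beta)|\le e^{-\ell},\qquad \sum_\beta|\psi_j(\beta)|\le C\ell^3. \tag{6}
$$

On the same event, for $\alpha\in B(\ell)$ and $\tau>0$,

$$
\sum_{j:\ |\omega_j|\ge1/\ell,\ |\psi_j(\alpha)|<\tau}|\psi_j(\alpha)|^2\le\tau\sum_\beta\sum_{|\omega_j|\ge1/\ell}|\psi_j(\alpha)\psi_j(\beta)|\le C\tau\ell^6. \tag{7}
$$

Here I used $\sum_\beta|\psi_j(\beta)|\ge1$ and $\sum_j|\psi_j(\alpha)\psi_j(\beta)|\le1$.

Lemma 2 cannot be applied directly, since no segment contains the soft modes. However, a process of order $d$ involves at most $d$ frequency scales. One can always find an empty scale, below which the modes carry too little energy to repair the mismatch of those above.

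Call a list $j_1,\dots,j_q$ *unbalanced in $i$* if $i$ and $-i$ occur in it different numbers of times. Such lists describe the processes that change $I_i$.

**Lemma 3.** *For each $d\ge2$ there is an integer $D$ with the following property. Suppose $x$ is farther than $L^{7D}$ from the ends. With probability at least $1-C/L$ there is a set of modes $\mathcal V=-\mathcal V$ such that*

$$
\sum_{j\notin\mathcal V}|\psi_j(\alpha)|^2\le e^{-L/2}\qquad(\alpha\in B(L)), \tag{8}
$$

*and every list of $q\le d$ members of $\mathcal V$ that is unbalanced in some $i$ with $\omega_i\ge1/L$ satisfies*

$$
|\omega_{j_1}+\dots+\omega_{j_q}|\ge L^{-D}. \tag{9}
$$

*Proof.* Again take $L$ large. Set $\ell_0=L$, $\ell_{p+1}=\ell_p^{7\nu+1}$ and $D=(7\nu+1)^d$, so that $\ell_d=L^D$. For $p=0,\dots,d$, require $\mathcal L(\ell_p)$, and require the conclusion of Lemma 2 for the segment $\Lambda_p$ of random sites in $B(2\ell_p^6)$. These requirements fail with total probability at most $C/L$.

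Let $\mathcal V$ contain all modes with $|\omega_j|<1/\ell_d$ and all modes with $\max_{B(L)}|\psi_j|\ge e^{-L}$. Equation (7) at scale $\ell_d$ gives Eq. (8).

Take an unbalanced list. At most $d-1$ of its frequencies have modulus below $1/L$. So one of the $d$ intervals $[1/\ell_{p+1},1/\ell_p)$, $p<d$, contains none of these moduli.

The members with $|\omega_j|\ge1/\ell_p$ are $\ell_p$-near. By Eq. (6), their restrictions to $\Lambda_p$ solve its eigenvalue equation with error $Ce^{-\ell_p}$. The gaps of $\Lambda_p$ are at least $\ell_p^{-C}$. Hence each restriction, and its frequency, is within $\ell_p^Ce^{-\ell_p}$ of an eigenvector and frequency of $\Lambda_p$. By orthogonality, different $|j|$ correspond to different eigenvectors.

These members thus form an integer combination of frequencies of $\Lambda_p$, up to an exponentially small error. The coefficient belonging to $i$ is nonzero. By Lemma 2 their sum has modulus at least $\frac12\ell_p^{-7\nu}$. The other members contribute at most $d/\ell_{p+1}$. The total is therefore at least $1/\ell_{p+1}\ge L^{-D}$ in modulus. ∎

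I turn to the anharmonic terms. The bracket of two polynomials is a finite sum of contractions through $A$. It has degree at most $\deg f+\deg g-2$, and it equals the Poisson bracket if one factor is quadratic. For bounded degrees,

$$
\|\{f,g\}\|_1\le C\|f\|_1\|g\|_1,\qquad \|\{f,V_k\}\|_1\le C\|f\|_1 . \tag{10}
$$

The second bound holds because each variable fails to commute with at most two terms of $V_k$. That bracket extends the support of $f$ by at most one index.

From now on,

$$
d=n+2,\qquad \ell=\lceil\lambda^{-2\kappa}\rceil,\qquad L_1=\ell^6,\qquad L_{k+1}=L_k^{D+2}.
$$

Call a quantity *moderate* if it is $O(\ell^C)$ with $C$ independent of $\kappa$, and *negligible* if it is $O(\ell^{-r})$ for every $r$. For polynomials these words refer to $\|\cdot\|_1$.

Call $x$ *good* if it is farther than $L_n^{7D}$ from the ends, $\mathcal L(\ell)$ holds, and the conclusion of Lemma 3 holds for $L_1,\dots,L_n$. A mode is *exceptional* if it is not $\ell$-near to any good $x$.

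At most $CN/\ell$ modes have $\omega_i<1/\ell$. Count the other exceptional modes by inserting $1=\sum_x|\psi_i(x)|^2$. A bad $x$ contributes at most one. A good $x$ contributes at most $C\ell^6e^{-\ell}$, by Eq. (7). The expected number of exceptional modes is thus at most $CN/\ell+\ell^C$. For small $\kappa$ and $\lambda$, and $N\ge1/\lambda$, this is below $\lambda^\kappa N$.

Fix a good $x$ and an $\ell$-near mode $i>0$, and write $I=I_i$. The flow $R_\theta$ generated by $I$ rotates the phase of $b_i$ and commutes with the harmonic flow $e^{tA}$. Let $\Pi f$ be the average of $f\circ R_\theta$ over $\theta$, so that $\{I,\Pi f\}=0$. I remove only the terms that change $I$. Resonances among the other modes, including the sound waves, then need no control. A time filter of the kind used by Hastings and Wen [16] keeps the transformation local.

**Lemma 4.** *Let $L$ be one of $L_1,\dots,L_n$. Let $f$ be moderate, of degree at most $d$, and supported in $B(L)$. There is a moderate $S$, of degree at most $\deg f$ and supported in $B(L^{D+1})$, such that $\{S,V_0\}+f-\Pi f$ is negligible.*

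*Proof.* Choose a Schwartz function $\varphi$ with integral one whose Fourier transform $\hat\varphi$ vanishes outside $(-1,1)$. Put $\delta=L^{-D}$ and $f_t=(f-\Pi f)\circ e^{tA}$, and define

$$
S'=\int dt\,\delta\varphi(\delta t)\int_0^tf_s\,ds,\qquad G=\int dt\,\delta\varphi(\delta t)f_t .
$$

Since $df_t/dt=\{f_t,V_0\}$, we have $\{S',V_0\}+f-\Pi f=G$.

The Taylor series of the exponential gives

$$
\sum_{\beta:\,|\beta-\alpha|>r}|(e^{tA})_{\alpha\beta}|\le e^{C|t|-r}.
$$

Together with orthogonality, this bounds each absolute row sum by $C(1+|t|)$. The entries of $R_\theta e^{tA}-e^{tA}$ are at most $4|\psi_i(\alpha)\psi_i(\beta)|$. By Eq. (6), $\|f_t\|_1\le C(\ell^3+|t|)^d\|f\|_1$. So $S'$ and $G$ are moderate.

The same bounds show that the part of $f_t$ reaching outside $B(L^{D+1})$ is negligible for $|t|\le cL^{D+1}$. Larger times have $|\delta t|>cL$ and contribute negligibly, because $\varphi$ is Schwartz. Hence the parts of $S'$ and $G$ reaching outside $B(L^{D+1})$ are negligible. Let $S$ be the remaining part of $S'$.

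To bound the rest of $G$, use the Euclidean norm of the coefficient tensors, which is unchanged on passing to the mode basis. In that basis, $f\mapsto G$ multiplies the monomial with indices $j_1,\dots,j_q$ by zero if the list is balanced in $i$, and by $\hat\varphi((\omega_{j_1}+\dots+\omega_{j_q})/\delta)$ otherwise. By Eq. (9), it annihilates every monomial with all indices in $\mathcal V$. By Eq. (8), the other monomials of $f$ have total Euclidean norm at most $de^{-L/4}\|f\|_1$. Only a moderate number of coefficients have all indices in $B(L^{D+1})$, so this part of $G$ is negligible in $\|\cdot\|_1$ as well. Equation (10) bounds $\{S-S',V_0\}$ and completes the proof. ∎

*Proof of (a).* Let $S=\sum_{k=1}^n\lambda^kS_k$ and $\mathrm{ad}_Sf=\{S,f\}$. As formal series,

$$
e^{\mathrm{ad}_S}H=V_0+\sum_{k\ge1}\lambda^kZ_k,\qquad Z_k=\{S_k,V_0\}+V_k+F_k\quad(k\le n).
$$

Here $V_k=0$ for $k>2$, and $F_k$ is a fixed finite combination of nested brackets of $S_1,\dots,S_{k-1}$ with one of $V_0,V_1,V_2$. In particular $F_1=0$.

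Suppose each $S_r$ with $r<k$ is moderate, has degree at most $r+2$, and is supported in $B(L_r^{D+1})$. By Eq. (10), $F_k$ is moderate, has degree at most $k+2$, and is supported in $B(L_k)$. Let $V_k'$ be the part of $V_k$ in $B(L_k)$. By Eq. (6), $\{I,V_k-V_k'\}$ is negligible. Define $S_k$ by Lemma 4 with $f=V_k'+F_k$. Then $\{I,Z_k\}$ is negligible, and the induction continues up to $k=n$.

Write $e^{-\mathrm{ad}_S}I=\sum_k\lambda^kI^{(k)}$, and let $\tilde I$ be the sum up to $k=n$. Each $I^{(k)}$ is moderate and has degree at most $k+2$. By the Jacobi identity,

$$
\{e^{-\mathrm{ad}_S}I,H\}=e^{-\mathrm{ad}_S}\{I,e^{\mathrm{ad}_S}H\}.
$$

The coefficients on the right are negligible through order $n$. Up to negligible terms, therefore,

$$
\{\tilde I,H\}=\lambda^{n+1}\big(\{I^{(n)},V_1+\lambda V_2\}+\{I^{(n-1)},V_2\}\big).
$$

For fixed $\kappa$, negligible terms are smaller than every power of $\lambda$. For small $\lambda$ we obtain

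$$
\|\tilde I-I\|_1\le\ell^C\lambda,\qquad\|\{\tilde I,H\}\|_1\le\ell^C\lambda^{n+1}. \tag{11}
$$

A small enough $\kappa$ gives (a). ∎

To pass from Eq. (11) to the dynamics, I need local moments of the interacting states that are bounded uniformly in $N$. Let $E_{\rm g}$ be the quantum ground-state energy and $\mathcal K=H-E_{\rm g}$. Let $P$ be the spectral projection onto $\mathcal K\le\omega_{\max}+1$. The potential is a confining polynomial, so the spectrum is discrete and the eigenfunctions are Schwartz functions. This justifies the operator manipulations below.

**Lemma 5.** *Fix $r$, and let $W$ be any ordered product of at most $r$ of the $z_\alpha$. For small $\lambda$, we have $\|WP\|\le C$, and $\langle W^\dagger W\rangle\le C$ in the classical and quantum Gibbs states.*

*Proof. Low-energy states.* Let $H_a=p_a^2/2M_a+U_a+U_{a+1}$, omitting absent springs. Then $H-H_a$ is the sum of the Hamiltonians of the two fragments left when atom $a$ is removed. Their center-of-mass kinetic energies are nonnegative, so $H-H_a\ge E_{\rm g}'+E_{\rm g}''$, the sum of their ground-state energies.

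As a trial state in the bond variables, take the two fragment ground states times fixed real Gaussians for bonds $a$ and $a+1$. The kinetic cross terms have zero mean, so $E_{\rm g}\le E_{\rm g}'+E_{\rm g}''+C$. Thus $H_a\le\mathcal K+C$. Since $U_a\ge y^2/8$, it follows that $z_\alpha^2\le C(\mathcal K+1)$ for every $\alpha$.

Let $X_r<\infty$ be the largest $\|WP\|$ among products of length at most $r$. For such a $W$ and a unit vector $\Phi=P\Phi$,

$$
\|z_\alpha W\Phi\|^2\le C|\langle W\Phi,W(\mathcal K+1)\Phi\rangle|+C|\langle W\Phi,[H,W]\Phi\rangle| .
$$

The commutator consists of boundedly many products of lengths at most $r$, $r+1$ and $r+2$, with coefficients $O(1)$, $O(\lambda)$ and $O(\lambda^2)$. In the longest ones, move one factor to the other side of the scalar product. This gives $X_{r+1}^2\le C(X_r^2+\lambda X_{r+1}^2)$. For small $\lambda$, induction from $X_0=1$ proves the claim.

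*Classical Gibbs state.* The momenta are Gaussian. The $y_a$ are independent, with densities proportional to $e^{-U_a/T}$. The bound is immediate.

*Quantum Gibbs state.* Use mass-weighted coordinates $q$ in the center-of-mass hyperplane. Then $H=-\frac12\nabla^2+\mathcal U(q)$ and $z_{2a}=-\mathrm i\,v_a\cdot\nabla$, where $|v_a|\le1$. A shift by $v_a$ changes only $y_a$ and $y_{a+1}$, by bounded amounts. Let $\mathsf E$ be the Feynman–Kac average over closed paths of duration $1/T$.

This measure is the Gaussian one for the potentials $y^2/8$, multiplied by a log-concave factor. By the Brascamp–Lieb theorem [17], applied to time-discretized paths, such a factor does not increase the centered absolute moments of order at least one of any linear functional. The Gaussian variance of $y_a$ is at most $4(T+\omega_{\max})$, so the centered moments of $y_a$ are bounded.

The mean $\bar y$ of $y_a$ is bounded too. Stationarity of the momentum conjugate to $y_a$ gives $\langle U_a'(y_a)\rangle=0$. Expanding this cubic about $\bar y$ yields $|\bar y|/4\le|U_a'(\bar y)|\le C\lambda(1+|\bar y|)$.

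For the momenta, write a path from $q$ to $q+v$ as a closed path plus the drift $sTv$. For a polynomial $F$ in the $y_a$, this gives

$$
\langle Fe^{v\cdot\nabla}\rangle=e^{-T|v|^2/2}\,\mathsf E\Big[F(q(0))\exp\Big(-\int_0^{1/T}\big[\mathcal U(q(s)+sTv)-\mathcal U(q(s))\big]ds\Big)\Big].
$$

Set $v=\sum\theta_av_a$ and differentiate at $\theta=0$. Each derivative involves polynomials in boundedly many $y_a(s)$, and Hölder's inequality bounds it. Finally, the commutation relations turn $W^\dagger W$ into a bounded combination of products with all $y_a$ on the left. ∎

*Proof of (b) and (c).* Start from the identity

$$
I(t)-I=(I-\tilde I)(t)-(I-\tilde I)+\int_0^t\{\tilde I,H\}(s)\,ds .
$$

The Gibbs state and $P$ are invariant under the dynamics. Equation (11), Lemma 5 and the triangle inequality therefore give

$$
\big\langle(I(t)-I)^2\big\rangle^{1/2}\le\ell^C\lambda,\qquad\|(I(t)-I)P\|\le\ell^C\lambda\qquad(|t|\le\lambda^{-n}). \tag{12}
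$$

For small $\kappa$ the first bound is (b).

For (c), write $b=b_i$. We have $[H,b]=-\omega_ib+\lambda F$, where $F$ is a moderate polynomial of degree at most three. Hence

$$
(\mathcal K+\omega_i)b\Omega=\lambda F\Omega,\qquad(\mathcal K-\omega_i)b^\dagger\Omega=-\lambda F^\dagger\Omega .
$$

Since $1/\ell\le\omega_i\le\omega_{\max}$, both $\|b\Omega\|$ and $\|(1-P)b^\dagger\Omega\|$ are at most $\ell^C\lambda$. Also $\|b^\dagger\Omega\|\ge1$.

Let $\Psi$ be the initial state, $\Phi=P\Psi$, and $\mathcal Q$ the projection onto $I\ne1$. Since $\|\mathcal Qb^\dagger\Omega\|^2\le2\|b\Omega\|^2$, both $\|\Psi-\Phi\|$ and $\|\mathcal Q\Phi\|$ are at most $\ell^C\lambda$. Fix an integer $r>4/\epsilon$. Hölder's inequality and Lemma 5 give, for small $\lambda$,

$$
\|(I-1)\Phi\|\le\|\mathcal Q\Phi\|^{1-1/r}\|(I-1)^r\Phi\|^{1/r}\le\ell^C\lambda^{1-1/r}.
$$

Because $I$ has integer spectrum, Eq. (12) now yields

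$$
\|\mathcal Qe^{-\mathrm iHt}\Psi\|\le\|\Psi-\Phi\|+\|(I(t)-I)\Phi\|+\|(I-1)\Phi\|\le\ell^C\lambda^{1-\epsilon/4}.
$$

Squaring and taking $\kappa$ small proves (c). ∎

The same estimates show what becomes of the three-locon rate. For random springs, Ref. [3] considers

$$
\tilde\Gamma_i=\sum_{j,k}J_{ijk}^2\,\delta(\omega_i-\omega_j-\omega_k),\qquad J_{ijk}=\sum_a\eta_ae^i_ae^j_ae^k_a,
$$

where $\eta_a=\pm1$ and $e^0,\dots,e^N$ are the orthonormal displacement patterns. Completeness gives

$$
\sum_kJ_{ijk}^2=\sum_a(e_a^i)^2(e_a^j)^2,\qquad\sum_{j,k}J_{ijk}^2=1. \tag{13}
$$

The second identity is an exact form of the compensation between rare and strong overlaps found there. Every mode has the same total coupling, however localized it is.

Almost none of this coupling is resonant. Replace the delta function by a normalized box of half-width $\gamma=L_1^{-D}$. Omit the terms with $j=i$ or $k=i$, which leave $I_i$ unchanged. A nonexceptional mode $i$ belongs to the set $\mathcal V$ at scale $L_1$, by Eq. (8). By Eq. (9), every remaining term then has $j$ or $k$ outside $\mathcal V$. Since $(e_a^j)^2\le2|\psi_j(2a)|^2$, Eqs. (6), (8) and (13) show that these terms have negligible total weight. Thus, outside a vanishing fraction of modes, $\tilde\Gamma_i$ tends to zero faster than any power of the resolution $\gamma$. This is compatible with the smooth averaged rates of Ref. [3], but those rates are not the inverse lifetimes of typical modes as $\lambda\to0$.

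In summary, almost all modes of a weakly anharmonic random chain outlive every power of $1/\lambda$, at zero and at positive temperature. No process of finite order, whether among locons or assisted by propagons, sets their lifetime. The result is asymptotic: the proof gives very small values of $\kappa$ and $\lambda_0$, and no upper bound on the lifetime. It does not address three-dimensional glasses, where extended modes at high frequency can provide a true continuum.
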